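# Occupation times of asymmetric exclusion at density one half: the $t^{4/3}$ law and a non-Gaussian limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a stationary finite-range exclusion process on $\mathbb Z$ with nonzero drift and density $1/2$. We prove the conjecture that the occupation time of a site has variance of order $t^{4/3}$. For nearest-neighbour jumps we also find the exact constant and the scaling limit. The limit has the covariance of fractional Brownian motion with Hurst index $2/3$, but is not a Gaussian process. The main step is a local limit theorem for the second class particle, derived from Aggarwal's identity for two-sided Bernoulli initial data.

## 1. Introduction

Let $\eta_t$ be the exclusion process on $\mathbb Z$ with finite-range jump rates $p(\cdot)$, whose symmetrization is irreducible. Its drift is $\mathsf m=\sum_x xp(x)$. Start it from the Bernoulli product measure $\nu_\rho$. For a local function $f$, put
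$$\bar f(\rho)=\int f\,d\nu_\rho,\qquad \Gamma_f(t)=\int_0^t f(\eta_s)\,ds .$$
The centred occupation time of the origin is the case $f_0=\eta(0)-\rho$.

### Previous results

When $\mathsf m=0$, the occupation time has variance of order $t^{3/2}$ and scales to fractional Brownian motion of index $3/4$ [K, S1, GJ]. When $\mathsf m\ne0$ and $\rho\ne1/2$, it is diffusive [SS, S2].

In the remaining case, $\mathsf m\neq0$ and $\rho=1/2$, the variance is conjectured to be of order $t^{4/3}$; see [S3, §1] and [BGS, §1.4]. The best known bounds, also those reported in the recent paper [GYZ], are:

- a lower bound $t^{5/4}$ in the sense of Laplace transforms, due to Bernardin [B];
- an upper bound $t^{3/2}$ [S3, LM].

To our knowledge, no scaling limit was known in this case, even for totally asymmetric jumps (TASEP).

The variance is determined by the two-point function $S(x,t)=\operatorname{Cov}(\eta_t(x),\eta_0(0))$ at the single site $x=0$. The scaling form of $S$ was predicted in [BKS, PS]. It has been proved after averaging over order $t^{2/3}$ sites, by Baik, Ferrari and Péché [BFP] for TASEP and by Landon and Sosoe [LS] for ASEP. These results build on [FS] and [A]. The authors of [BFP] remark that their TASEP analysis could be improved to pointwise convergence, but do not carry this out. Averaged convergence does not determine $S(0,t)$.

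### New results

Let $F_w$ be the Baik–Rains distribution with parameter $w$. Set
$$g_{\rm sc}(w)=\int s^2\,dF_w(s),\qquad f_{\rm KPZ}=\tfrac14 g_{\rm sc}'' .$$

**Theorem 1 (variance).** Let $\rho=1/2$ and $\mathsf m\ne0$. Let $f$ be local, with $\bar f(1/2)=0$ and $\bar f'(1/2)\neq0$.

(a) There are $c,C>0$ such that $ct^{4/3}\le \operatorname{Var}\Gamma_f(t)\le Ct^{4/3}$ for all large $t$.

(b) We have $f_{\rm KPZ}(0)>0$, and for nearest-neighbour jumps
$$\lim_{t\to\infty}t^{-4/3}\operatorname{Var}\Gamma_f(t)=9\cdot2^{-10/3}f_{\rm KPZ}(0)\,|\mathsf m|^{-2/3}\,\bar f'(1/2)^2 .$$

From now on, *ASEP* means nearest-neighbour jumps with $p(1)-p(-1)=1$ and $q=p(-1)/p(1)\in[0,1)$. Reflection and a time change reduce every nearest-neighbour process with drift to this case.

Let $\mathcal L$ be the directed landscape [DOV], and let $B$ be an independent two-sided Brownian motion with $\operatorname{Var}B(y)=2|y|$. The stationary KPZ fixed point is
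$$\mathfrak h(t,x)=\sup_y\{B(y)+\mathcal L(y,0;x,t)\},\qquad \mathfrak h(0,\cdot)=B .$$
Define
$$\mathcal A^\ell(t)=\frac1\ell\int_0^t\big(\mathfrak h(s,\ell)-\mathfrak h(s,0)\big)\,ds .$$

**Theorem 2 (scaling limit).** The limit $\mathcal A(t)=\lim_{\ell\downarrow0}\mathcal A^\ell(t)$ exists in $L^2$ and has a continuous version.

(a) For ASEP with $\rho=1/2$ and every local $f$ with $\bar f(1/2)=0$,
$$\big(2N^{-2/3}\,\Gamma_f(2Nt)\big)_{t\ge0}\Longrightarrow \bar f'(1/2)\,\mathcal A\qquad\text{in }C([0,\infty)).$$

(b) The process $\mathcal A$ is centred, is self-similar with index $2/3$, and has stationary increments. Moreover $\mathbb E\mathcal A(t)^2=9f_{\rm KPZ}(0)\,t^{4/3}$.

(c) $\mathcal A$ is not a Gaussian process. In particular, it is not a fractional Brownian motion.

Both theorems rest on the following result, which holds at every density. Put $\chi=\rho(1-\rho)$ and $v=1-2\rho$. Let $Q_t$ be the position of a second class particle started at $0$, with the other sites initially i.i.d. Bernoulli$(\rho)$.

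**Theorem 3 (local limit theorem).** For ASEP, every $\rho\in(0,1)$ and every $A<\infty$,
$$\lim_{t\to\infty}\ \max_{|x-vt|\le At^{2/3}}\left|\,2\chi^{1/3}t^{2/3}\,\mathbb P(Q_t=x)-f_{\rm KPZ}\Big(\frac{x-vt}{2\chi^{1/3}t^{2/3}}\Big)\right|=0 .$$

### Method

Aggarwal [A] reaches two-sided Bernoulli data by fusing rows of a vertex model and continuing analytically in their number. This gives a Fredholm determinant for the current minus an independent random shift.

We use this identity exactly, at finite time. The law of the shift does not depend on $x$, so the shift disappears from the discrete Laplacian of the variance, which is $2S(x,t)$. We continue the determinant to complex values of position and height, and prove a crude growth bound. Markov's polynomial inequality combines that bound with tail estimates at lattice points. The outcome is that the variance of the current is smooth on the scale $t^{2/3}$, up to an error small enough to survive two lattice differences.

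## 2. Results used

Let $J_t(x)$ be the number of particles that start at sites $\le0$ and are at sites $>x$ at time $t$, minus the number that start at sites $>0$ and are at sites $\le x$. For stationary ASEP, $\mathbb EJ_t(x)=\chi t-\rho x$. Write $\bar J=J-\mathbb EJ$. Constants $c,C$ may depend on the rates, $\rho$ and $A$, but not on $t$.

**(I1) Second class particle** [BS, §2]. For stationary ASEP, $S(x,t)=\chi\mathbb P(Q_t=x)$ and $\operatorname{Var}J_t(x)=\chi\mathbb E|Q_t-x|$. Hence
$$2S(x,t)=\operatorname{Var}J_t(x+1)-2\operatorname{Var}J_t(x)+\operatorname{Var}J_t(x-1).\tag{1}$$

**(I2) One-point limit** ([A, Theorem 1.4]; [FS] for $q=0$). If $x=\lfloor vt+2\chi^{1/3}wt^{2/3}\rfloor$, then $-\chi^{-2/3}t^{-1/3}\bar J_t(x)$ converges in law to $F_w$.

**(I3) Tails.** For large $t$, $|x-vt|\le At^{2/3}$ and $u\ge0$,
$$\mathbb P(|\bar J_t(x)|>ut^{1/3})\le Ce^{-cu}.\tag{2}$$
For $q=0$ this follows from [BFP, Propositions 1 and 2]. For $q>0$, [LS, Theorem 2.4] gives the stronger bound $Ce^{-cu^{3/2}}$ for $u$ up to order $t^{2/3}$. Larger $u$ are covered because $|J_t(x)|$ is at most $|x|$ plus a Poisson variable of mean $Ct$. The stronger bound also shows that $F_0$ has tails $O(e^{-cu^{3/2}})$.

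**(I4) Aggarwal's identity** [A, Theorem 4.8]. Let $0<q<1$ and $0<b_2<b_1<1$. Start ASEP from the product measure with density $b_1$ on sites $\le0$ and $b_2$ on sites $>0$. Put $\beta_i=b_i/(1-b_i)$, $\omega=\beta_2/\beta_1$ and $\phi(k)=1/(-q^k;q)_\infty$. For integers $x,k$,
$$(\omega;q)_\infty\sum_{M\ge0}\frac{\omega^M}{(q;q)_M}\,\mathbb E\,\phi(J_t(x)+k-M)=\sum_{n\ge0}\frac1{n!}\oint_{\mathcal C^n}\det[\mathsf K(W_i,W_j)]\prod_j\frac{dW_j}{2\pi i},\tag{3}$$
where
$$\mathsf K(W,W')=\oint_{\mathcal C'}\vartheta\Big(\log\frac VW\Big)\Big(\frac VW\Big)^k\frac{g(W)}{g(V)}\,\frac{dV}{2\pi i\,V(W'-V)},$$
$$g(W)=(W+q)^xe^{tq/(W+q)}\frac{(q\beta_2/W;q)_\infty}{(W/(q\beta_1);q)_\infty},\qquad \vartheta(u)=\frac{\pi}{\log q}\sum_{j\in\mathbb Z}\frac1{\sin\big(\frac{\pi}{\log q}(u+2\pi ij)\big)} .$$
Both contours are positively oriented and star-shaped about $0$. The contour $\mathcal C'$ encloses $q\beta_2$, but neither $-q$ nor $q\beta_1$. The contour $\mathcal C$ lies inside $q^{-1}\mathcal C'$ and encloses $\mathcal C'$ and $-q$, but not $q\beta_1$.

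The function $\vartheta$ is odd and $2\pi i$-periodic. Its poles are simple and lie in $(\log q)\mathbb Z+2\pi i\mathbb Z$. Near zero, $\vartheta(u)=1/u+O(u)$.

**(I5) Resolvents.** For a finite-range process with generator $\mathcal G$ and a centred local $f$, let $\mathcal R_f(\lambda)=\langle f,(\lambda-\mathcal G)^{-1}f\rangle_{\nu_\rho}$.

- (a) $\operatorname{Var}\Gamma_f(t)\le Ct\,\mathcal R_f(1/t)$ [S1, Lemma 3.9].
- (b) If $\mathsf m\ne0$, then $\mathcal R_f(\lambda)$ is comparable, uniformly in small $\lambda$, to the same quantity for TASEP with drift $\mathsf m$ [S2, Theorem 2.1].
- (c) If $\bar f'(\rho)=0$, then $\mathcal R_f(\lambda)=O(\log(1/\lambda))$ as $\lambda\downarrow0$. This holds for symmetric rates [BGS, §2.1], and symmetrizing the rates can only increase $\mathcal R_f$ [S3, §1].

**(I6) KPZ fixed point** [ACH, Theorem 2.10 and §4]. For stationary ASEP at $\rho=1/2$, the field $-2N^{-1/3}\bar J_{2Ns}(\lfloor2N^{2/3}y\rfloor)$ converges to $\mathfrak h(s,y)$ in finite-dimensional distributions. This is used only for Theorem 2.

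## 3. Holomorphic interpolation of the current

Sections 3 and 4 concern stationary ASEP at any density. Put $\varepsilon=t^{-1/3}$ and $\xi_x=\varepsilon^2(x-vt)$.

**Proposition 4.** There is an integer-valued random variable $Z$, independent of the process, whose law depends only on $q$ and has exponential tails, such that the following holds. Set
$$X_x=\varepsilon\big(\bar J_t(x)-Z+\mathbb EZ\big),\qquad \mathbb L_x=\varepsilon\big(\mathbb Z+\mathbb EJ_t(x)-\mathbb EZ\big).$$
For each $A$ and all large $t$, there is a holomorphic function $\mathcal F_t$ on $\{|\xi|<A\}\times\mathbb C$ with
$$|\mathcal F_t(\xi,s)|\le \exp\big(C(1+|s|)^4\big),\tag{4}$$
$$\mathcal F_t(\xi_x,s)=\mathbb E(X_x+s)_+\qquad\text{for } x\in\mathbb Z,\ |\xi_x|<A,\ s\in\mathbb L_x.\tag{5}$$

### 3.1 Contours

Let $\beta=\rho/(1-\rho)$ and $u_*=-\log\beta+i\pi$. On the strip $|\operatorname{Im}u|\le\pi$ with $u_*$ and $\bar u_*$ removed, define
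$$r(u)=\frac{\beta e^u}{1+\beta e^u},\qquad \Lambda(u)=\log(1-\rho+\rho e^u)-\rho u,\qquad \Phi=v\Lambda-(r-\rho)+\chi u,$$
using the branch with $\Lambda(0)=0$. Since $r'=r(1-r)$ and $\Lambda'=r-\rho$,
$$\Phi'=(r-\rho)^2,\qquad \Lambda(u)=O(u^2),\qquad \Phi(u)=\chi^2u^3/3+O(u^4).\tag{6}$$

**Lemma 5.** For every $d>0$ there are even Lipschitz functions $h_\pm$ on $[-\pi,\pi]$ such that
$$h_\pm(0)=0,\qquad 0\le h_+-h_-\le2d,\qquad h_-(\pi)<-\log\beta<h_+(\pi),$$
$$\pm\operatorname{Re}\Phi(h_\pm(\theta)+i\theta)\le-c|\theta|^3 .\tag{7}$$

*Proof.* By conjugation it suffices to treat $\theta\ge0$. The map $r$ sends $\{0<\operatorname{Im}u<\pi\}$ conformally onto the upper half-plane, and $d\Phi/dr=(r-\rho)^2/(r(1-r))$. Along the two rays $r=\rho+y(\pm1+i)$, $y>0$, direct computation gives
$$\frac{d}{dy}\operatorname{Re}\Phi=\mp\frac{2y^2(\chi+2y^2)}{|r(1-r)|^2}.$$
So $\pm\operatorname{Re}\Phi<0$ on these rays.

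Fix $\theta\in(0,\pi)$. As $a$ increases through $\mathbb R$, the point $r(a+i\theta)$ traces a circular arc from $0$ to $1$. Since $\rho$ lies on its chord, the arc crosses each ray exactly once, transversally, at values $a_-(\theta)<a_+(\theta)$. Between these values,
$$\partial_a\operatorname{Re}\Phi=\operatorname{Re}\big[(r-\rho)^2\big]<0 .$$
Hence $\operatorname{Re}\Phi$ has a unique zero $h(\theta)\in(a_-,a_+)$. The functions $a_\pm$ and $h$ are smooth by the implicit function theorem. Put
$$h_+=\min(a_+,h+d),\qquad h_-=\max(a_-,h-d).$$
The left side of (7) is then negative on $(0,\pi)$.

Near $\theta=0$, conformality of $r$ at $0$ shows that $a_\pm$ extend smoothly, with $a_\pm=\pm\theta+O(\theta^2)$. Thus $h_\pm=a_\pm$ there, and (6) gives (7) for small $\theta$.

Near $u_*$ we have $r=(u-u_*)^{-1}+O(1)$. For small $\tau>0$ this gives
$$h_\pm(\pi-\tau)=a_\pm(\pi-\tau)=-\log\beta\pm\tau+O(\tau^2).$$
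Redefine $h_\pm$ to be constant on $[\pi-\tau,\pi]$. On the new segments, $\pm\operatorname{Re}r\ge1/(3\tau)$ and $\operatorname{Re}\Phi=-\operatorname{Re}r+O(\log(1/\tau))$. The signs are therefore preserved if $\tau$ is small. Compactness gives (7) away from zero. ∎

Fix $d=\min(1,\frac14\log(1/q))$, with $d=1$ if $q=0$. For $a>0$ define the upward-oriented curves
$$\mathcal W_a=\{a+h_+(\theta)+i\theta\},\qquad \mathcal Z_a=\{-a+h_-(\theta)+i\theta\},\qquad |\theta|\le\pi .$$

### 3.2 The identity in logarithmic variables

Let $0<\delta\le\varepsilon/2$. In (I4) take $\beta_1=\beta e^\delta$ and $\beta_2=\beta e^{-\delta}$, so that $\omega=e^{-2\delta}$. Call the common value in (3) $D_\delta$. Put
$$\xi=\xi_x,\qquad s=\varepsilon(k+\chi t-\rho x).\tag{8}$$
Up to a factor independent of $u$, the function $e^{-ku}g(q\beta e^u)$ equals $H(u)\Pi(u)$, where
$$H(u)=\exp\big(t\Phi(u)+\xi\varepsilon^{-2}\Lambda(u)-su/\varepsilon\big),\qquad \Pi(u)=\frac{(e^{-\delta-u};q)_\infty}{(e^{u-\delta};q)_\infty}.$$

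Substitute $W=q\beta e^w$ and $V=q\beta e^z$. By Lemma 5, the curves $\mathcal W_{\delta/2}$ and $\mathcal Z_{\delta/2}$ give admissible contours for large $t$. Define
$$K_1(u)=\varepsilon\vartheta(u),\qquad K_2(u)=\frac{\varepsilon}{1-e^{-u}} .$$
Pull the $z$-integrals out of the determinant in (3) and symmetrize over the $z_i$. This gives
$$D_\delta=\sum_{n\ge0}\frac{(-1)^n}{n!^2}\int\det[K_1(w_j-z_i)]\det[K_2(w_j-z_i)]\prod_{j=1}^n\mu_+(dw_j)\,\mu_-(dz_j),\tag{9}$$
$$\mu_+(dw)=H(w)\Pi(w)\frac{dw}{2\pi i\varepsilon},\qquad \mu_-(dz)=\frac{1}{H(z)\Pi(z)}\,\frac{dz}{2\pi i\varepsilon}.$$

Formula (9) extends to $q=0$, with $\vartheta(u)=\frac12\coth(u/2)$ and $\phi(k)=\mathbf 1_{k>0}+\frac12\mathbf 1_{k=0}$. To see this, use Poisson summation to write
$$\vartheta(u)=\sum_{m\in\mathbb Z}\frac{e^{-mu}}{1+q^m},\qquad 0<\operatorname{Re}u<\log(1/q).$$
With all other parameters fixed, the integrands converge uniformly as $q\downarrow0$, and Hadamard's inequality dominates the series. On the left of (3), the law of $J_t(x)$ is continuous in $q$ by the graphical construction.

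Now translate the contours horizontally to $\mathcal W=\mathcal W_\varepsilon$ and $\mathcal Z=\mathcal Z_\varepsilon$. The integrands are $2\pi i$-periodic, and the only poles crossed are $w=\delta$ and $z=-\delta$. So (9) remains true on the new contours, provided $\mu_\pm$ receives an atom at $\pm\delta$ of mass
$$\alpha_\pm=\frac{(\omega;q)_\infty}{\varepsilon\,(q;q)_\infty}\,H(\pm\delta)^{\pm1}.$$
Each atom is used at most once, because the determinants vanish when two variables of the same type coincide.

With these fixed contours and atoms, **we use (9) to define $D_\delta(\xi,s)$ for complex $\xi$ and $s$.**

### 3.3 A growth bound

**Lemma 6.** The function $D_\delta$ is holomorphic on $\{|\xi|<A\}\times\mathbb C$. Uniformly in large $t$ and $0<\delta\le\varepsilon/2$,
$$|D_\delta(\xi,s)|\le\frac\delta\varepsilon\exp\big(C(1+|s|)^4\big).$$

*Proof.* **Weights.** The function $\Pi$ is bounded on $\mathcal W$, and $1/\Pi$ is bounded on $\mathcal Z$. Indeed, $|u+\delta|$ and $|u-\delta|$ are comparable on these curves, which stay a fixed distance from the other zeros and poles.

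By (6) and (7), on $\mathcal W$ and $\mathcal Z$ respectively,
$$\pm\operatorname{Re}\Phi(u)\le-c|\theta|^3+C\varepsilon(|\theta|+\varepsilon)^2\le-c'|u|^3+C\varepsilon^3 .$$
Write $y=|u|/\varepsilon$. Then, for some $c_0>0$,
$$|H(u)|^{\pm1}\le\exp\big(C-c'y^3+Cy^2+|s|y\big)\le\exp\big(C(1+|s|)^{3/2}-2c_0y^3\big).\tag{10}$$
Also $\int e^{-c_0y^3}|du|/\varepsilon\le C$ on either curve.

**Determinants.** The two curves are Lipschitz graphs with horizontal separation between $2\varepsilon$ and $2d+2\varepsilon$. So there is $\varrho=c\varepsilon$ with the following property. For $a=1,2$ and $z\in\mathcal Z\cup\{-\delta\}$, the function $w\mapsto K_a(w-z)$ is holomorphic and bounded by $C$ within distance $2\varrho$ of $\mathcal W$. Similarly, $|K_a(\delta-z)|\le C$ for $z\in\mathcal Z$.

Consider a determinant of size $n$ or $n+1$ with bounded entries. Suppose that $n$ of its columns are $(K_a(w_j-z_i))_i$, with $w_j\in\mathcal W$ and $z_i\in\mathcal Z\cup\{-\delta\}$. Put $y_j=|w_j|/\varepsilon$. We claim that
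$$|\det|\;e^{-c_0\sum_j y_j^3}\le C^{n+1}(n+1)^{(n+1)/2}e^{-cn^{7/4}}.\tag{11}$$

Divide $\mathcal W$ into arcs of diameter at most $\varrho/2$, using $\theta$-intervals of length comparable to $\varepsilon$. Suppose one arc contains $w_1,\dots,w_m$. By Newton's interpolation formula, column operations replace each entry $\varphi(w_l)$, where $\varphi=K_a(\cdot-z_i)$, by
$$\varphi[w_1,\dots,w_l]\prod_{j<l}(w_l-w_j).$$
Cauchy's formula bounds the divided difference by $C\varrho^{1-l}$. The new entry is therefore at most $C2^{1-l}$. If arc number $b$ contains $n_b$ points, Hadamard's inequality gives
$$|\det|\le C^{n+1}(n+1)^{(n+1)/2}\,2^{-\sum_b\binom{n_b}2}.$$
If at least half of the $y_j$ exceed $n^{1/4}$, then $\sum y_j^3\ge n^{7/4}/2$. Otherwise at least $n/2$ points lie in $O(n^{1/4})$ arcs, and Cauchy–Schwarz gives $\sum_b\binom{n_b}2\ge cn^{7/4}-n$. In both cases (11) follows.

**Cancellation.** We have
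$$\frac{(\omega;q)_\infty}{(q;q)_\infty}=2\delta(1+O(\delta)),\qquad K_a(2\delta)=\frac{\varepsilon}{2\delta}(1+O(\delta)),\qquad \log H(\pm\delta)=O\Big(\frac\delta\varepsilon(1+|s|)\Big).$$
Put $\kappa=(\delta/\varepsilon)e^{C(1+|s|)}$, with $C$ large. Then each of the following is $O(\kappa)$:
$$\alpha_\pm,\qquad \alpha_+\alpha_-,\qquad \alpha_+\alpha_-K_a(2\delta),\qquad 1-\alpha_+\alpha_-K_1(2\delta)K_2(2\delta).$$

A term of (9) using exactly one atom already carries a factor $O(\kappa)$. Pair the term of order $n$ using no atoms with the term of order $n+1$ using both. Their sum is $(-1)^n/n!^2$ times the integral of
$$\Delta_1\Delta_2-\alpha_+\alpha_-\big(K_1(2\delta)\Delta_1+\widetilde\Delta_1\big)\big(K_2(2\delta)\Delta_2+\widetilde\Delta_2\big).$$
Here $\Delta_a$ is the $n\times n$ determinant, and $\widetilde\Delta_a$ is the $(n+1)\times(n+1)$ determinant with its corner entry $K_a(2\delta)$ replaced by $0$. After expansion, every product of two determinants has coefficient $O(\kappa)$.

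Bound one determinant in each product by (11) and the other by Hadamard's inequality. Then integrate using (10). Since $(n+1)^{n+1}/n!^2\le C^{n+1}$,
$$|D_\delta|\le C\kappa\sum_{n\ge0}\exp\big(C(n+1)(1+|s|)^{3/2}-cn^{7/4}\big)\le\frac\delta\varepsilon\exp\big(C(1+|s|)^{7/2}\big).$$
For fixed $\delta$, the same estimates give absolute and locally uniform convergence before pairing. So $D_\delta$ is holomorphic. ∎

### 3.4 Proof of Proposition 4

Let $Y$ and $Y'$ be integer-valued random variables, independent of each other and of the process, with $Y'\ge0$ and
$$\mathbb P(Y\le k)=\phi(k),\qquad \mathbb P(Y'\le M)=\frac{(q;q)_\infty}{(q;q)_M}\quad(M\ge0).$$
Both have exponential tails. Put $Z=Y+Y'-1$.

Fix $t,x,k$. Divide the left side of (3) by $1-\omega$ and let $\delta\downarrow0$. The law of $J_t(x)$ converges to its stationary law. Dominated convergence applies because $\phi(k)\le Ce^k$ and $\mathbb Ee^{J_t(x)}$ is bounded uniformly in the initial data. We obtain the exact formula
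$$\lim_{\delta\downarrow0}\frac{D_\delta}{1-\omega}=\sum_{M}\mathbb P\big(Y'\le M\le J_t(x)+k-Y\big)=\mathbb E\big(J_t(x)+k-Z\big)_+ .\tag{12}$$

By Lemma 6 and Montel's theorem, $\varepsilon D_\delta/(1-\omega)$ converges along a subsequence to a holomorphic function $\widetilde{\mathcal F}$ satisfying (4). Set $\mathcal F_t(\xi,s)=\widetilde{\mathcal F}(\xi,s+\varepsilon\mathbb EZ)$. Then (5) follows from (8) and (12). ∎

## 4. Proof of Theorem 3

The bound (4) grows rapidly in $s$. The next lemma shows that only its logarithm matters.

**Lemma 7.** Let $z_0\in\mathbb R$, $m>0$, and let $n\ge1$ be an integer. Let $\varphi$ be holomorphic near the disc $|z-z_0|\le3$, with $|\varphi|\le e^nm$ on the disc. Suppose $|\varphi|\le m$ on a set $\Sigma\subset I=[z_0-1,z_0+1]$, and every point of $I$ is within $1/(2n^2)$ of $\Sigma$. Then
$$|\varphi^{(k)}(z_0)|\le C_kn^{2k}m\qquad(k\ge0).$$

*Proof.* Let $P$ be the Taylor polynomial of $\varphi$ of degree $n$ at $z_0$. On $|z-z_0|\le1$,
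$$|\varphi-P|\le e^nm\sum_{j>n}3^{-j}\le m .$$
So $|P|\le2m$ on $\Sigma$. Markov's inequality $\|P'\|_I\le n^2\|P\|_I$ gives $\|P\|_I\le2m+\frac12\|P\|_I$. Hence $\|P^{(k)}\|_I\le4n^{2k}m$. Cauchy's estimate bounds $(\varphi-P)^{(k)}(z_0)$ by $k!\,m$. ∎

**Proposition 8.** For each $A$ and all large $t$, there is a function $V_t$ with $\|V_t\|_{C^3[-A,A]}\le C$ such that
$$\varepsilon^2\big(\operatorname{Var}J_t(x)+\operatorname{Var}Z\big)=V_t(\xi_x)+O(\varepsilon^5)\qquad\text{uniformly for }|\xi_x|\le A.$$

*Proof.* Apply Proposition 4 with $A+4$ in place of $A$. Let $\psi(s)=\mathbb E(s+\mathcal N)_+$, where $\mathcal N$ is standard normal. It extends to an entire function with $|\psi(s)|\le Ce^{|s|^2}$. So
$$G(\xi,s)=\mathcal F_t(\xi,s)-\psi(s)$$
also satisfies (4). Since $X_x$ is centred, (2) and (5) give
$$|G(\xi_x,s)|\le Ce^{-c|s|}\qquad(|\xi_x|\le A+1,\ s\in\mathbb L_x).\tag{13}$$

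Put $T=(\log t)^2$, and let $s_0\in[-T,T]$. Apply Lemma 7 to $G(\xi_x,\cdot)$ at $s_0$, with $m=Ce^{-c|s_0|}$ and $n=\lceil C(1+|s_0|)^4\rceil$. The mesh condition holds for large $t$, because $\mathbb L_x$ has spacing $\varepsilon$ and $n=O((\log t)^8)$. We get
$$|\partial_s^kG(\xi_x,s_0)|\le C_ke^{-c|s_0|/2}\qquad(|\xi_x|\le A+1).\tag{14}$$
Next apply Lemma 7 to $G(\cdot,s_0)$, using (14) with $k=0$. The points $\xi_x$ have spacing $\varepsilon^2$, so
$$|\partial_\xi^kG(\xi,s_0)|\le C_ke^{-c|s_0|/4}\qquad(\xi\in[-A,A]).\tag{15}$$

We now express the variance through $G$. Poisson summation gives, for every coset $\mathbb L$ of $\varepsilon\mathbb Z$ and every Schwartz function $\varphi$,
$$\Big|\varepsilon\sum_{s\in\mathbb L}\varphi(s)-\int\varphi\Big|\le C\varepsilon^5\|\varphi^{(5)}\|_{L^1}.\tag{16}$$
Let $\nabla^2$ denote the centred second difference in $s$ with step $\varepsilon$. For $s\in\mathbb L_x$, the variable $X_x+s$ takes values in $\varepsilon\mathbb Z$. Therefore
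$$\nabla^2G(\xi_x,s)=\varepsilon\,\mathbb P(X_x=-s)-\varepsilon^2\gamma(s),$$
where $\gamma$ is the standard normal density convolved with the triangular density on $[-\varepsilon,\varepsilon]$. Multiply by $s^2$ and sum by parts, which (13) justifies. Applying (16) to $s^2\gamma(s)$ gives
$$\mathbb EX_x^2=1+\frac{\varepsilon^2}6+2\varepsilon\sum_{s\in\mathbb L_x}G(\xi_x,s)+O(\varepsilon^5).$$

Let $\zeta$ be a smooth function supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. By (13), inserting $\zeta(s/T)$ in the sum causes an error $O(e^{-cT/2})=O(\varepsilon^5)$. By (14) and (16), we may then replace the sum by an integral, with error $O(\varepsilon^5)$. So we can take
$$V_t(\xi)=1+\frac{\varepsilon^2}6+2\operatorname{Re}\int G(\xi,s)\,\zeta(s/T)\,ds .$$
Its $C^3$ norm is bounded by (15). ∎

By (I2), the uniform integrability supplied by (2), and Proposition 8,
$$V_t(\xi)\longrightarrow\chi^{4/3}g_{\rm sc}\big(\xi/(2\chi^{1/3})\big)\qquad(|\xi|<A).$$
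The $C^3$ bound and the Arzelà–Ascoli theorem upgrade this to convergence in $C^2[-A,A]$.

Insert Proposition 8 into (1). The constant $\operatorname{Var}Z$ cancels. Since $\xi_{x\pm1}=\xi_x\pm\varepsilon^2$, Taylor's formula gives
$$2\varepsilon^2S(x,t)=\varepsilon^4V_t''(\xi_x)+O(\varepsilon^5).$$
Consequently, uniformly for $|\xi_x|\le A-1$,
$$t^{2/3}S(x,t)=\tfrac12\chi^{2/3}f_{\rm KPZ}\big(\xi_x/(2\chi^{1/3})\big)+o(1).$$
Since $S(x,t)=\chi\mathbb P(Q_t=x)$ and $A$ is arbitrary, Theorem 3 follows. The proof also shows that $f_{\rm KPZ}$ is continuous. ∎

## 5. Proof of Theorem 1

From now on $\rho=1/2$. Write $\Gamma^x(t)=\int_0^t(\eta_s(x)-\frac12)\,ds$ and $\sigma(t)^2=\operatorname{Var}\Gamma^0(t)$. Applying (I5a) and (I5c) to $f-\bar f'(1/2)f_0$ gives
$$\mathbb E\big(\Gamma_f(t)-\bar f'(1/2)\Gamma^0(t)\big)^2=O(t\log t).\tag{17}$$
So it suffices to treat $\Gamma^0$. By stationarity,
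$$\operatorname{Cov}(\Gamma^x(t),\Gamma^0(t))=\int_0^t(t-s)\big(S(x,s)+S(-x,s)\big)\,ds.\tag{18}$$

**Part (b).** For ASEP, Theorem 3 gives $t^{2/3}S(0,t)\to2^{-7/3}f_{\rm KPZ}(0)$. Since $\int_0^1(1-s)s^{-2/3}ds=9/4$, formula (18) yields
$$t^{-4/3}\sigma(t)^2\longrightarrow9\cdot2^{-10/3}f_{\rm KPZ}(0).\tag{19}$$
A time change supplies the factor $|\mathsf m|^{-2/3}$.

It remains to show that the limit is positive. By (I1) and (2), $\mathbb E|Q_s|\le Ct^{2/3}$ for $s\le t$ and large $t$. Choose $K$ so that $\mathbb P(|Q_s|\le Kt^{2/3})\ge1/2$ for these $s$. Each covariance in (18) is at most $\sigma(t)^2$. Summing over $|x|\le Kt^{2/3}$ gives
$$(2Kt^{2/3}+1)\,\sigma(t)^2\ge\chi t^2/2 .$$
Hence $f_{\rm KPZ}(0)>0$.

**Part (a).** We use Sethuraman's comparison (I5b), as Quastel and Valkó [QV] did for the diffusivity. For TASEP, Theorem 3 and $f_{\rm KPZ}(0)>0$ give
$$\mathcal R_{f_0}(\lambda)=\int_0^\infty e^{-\lambda t}S(0,t)\,dt\asymp\lambda^{-1/3}\qquad(\lambda\downarrow0).$$
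By (I5b), the same order holds for every finite-range process with drift. Then (I5a) and the trivial bound $\sigma(t)\le t$ give $\sigma(t)\le C_1t^{2/3}$ for all $t>0$.

For the lower bound, note that $\sigma$ is subadditive, by stationarity and Minkowski's inequality. Hence $\sigma(u)\le(u/t)\sigma(t)+C_1t^{2/3}$ for all $u,t>0$. For small $\lambda$,
$$c\lambda^{-7/3}\le2\lambda^{-2}\mathcal R_{f_0}(\lambda)=\int_0^\infty e^{-\lambda u}\sigma(u)^2\,du\le\frac{4\sigma(t)^2}{\lambda^3t^2}+\frac{2C_1^2t^{4/3}}\lambda .$$
Take $\lambda=1/(Kt)$, with $K$ a large constant. This gives
$$4K^3\sigma(t)^2\ge\big(cK^{7/3}-2C_1^2K\big)\,t^{4/3},$$
and the coefficient on the right is positive. ∎

## 6. Proof of Theorem 2(a) and (b)

Following the approach of [GJ], we replace one site by a spatial average. We first show that
$$\lim_{\ell\downarrow0}\ \limsup_{t\to\infty}\ \max_{|x|\le\ell t^{2/3}}t^{-4/3}\,\mathbb E\big(\Gamma^x(t)-\Gamma^0(t)\big)^2=0.\tag{20}$$
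By (18), the expectation equals
$$2\int_0^t(t-s)\big(2S(0,s)-S(x,s)-S(-x,s)\big)\,ds .$$
Fix $\tau>0$. Since $S\ge0$ and $S(0,s)\le Cs^{-2/3}$, the range $s\le\tau t$ contributes at most $C\tau^{1/3}t^{4/3}$. On the remaining range Theorem 3 applies uniformly. By continuity of $f_{\rm KPZ}$, that range contributes zero in the iterated limit. Letting $\tau\downarrow0$ proves (20).

Define
$$\mathcal A_N(t)=2N^{-2/3}\Gamma^0(2Nt),\qquad Y_N^\ell(s)=2N^{-1/3}\sum_{1\le x\le2\ell N^{2/3}}\big(\eta_{2Ns}(x)-\tfrac12\big),$$
$$\mathcal A_N^\ell(t)=\frac1\ell\int_0^tY_N^\ell(s)\,ds=\frac1{2\ell N^{2/3}}\sum_{1\le x\le2\ell N^{2/3}}2N^{-2/3}\Gamma^x(2Nt).$$
By (19) and (20),
$$\lim_{\ell\downarrow0}\limsup_{N\to\infty}\|\mathcal A_N^\ell(t)-\mathcal A_N(t)\|_{L^2}=0.\tag{21}$$

Fix $\ell$. Since $J_t(x-1)-J_t(x)=\eta_t(x)$, (I6) shows that $Y_N^\ell$ converges to $\mathfrak h(\cdot,\ell)-\mathfrak h(\cdot,0)$ in finite-dimensional distributions. Each $Y_N^\ell(s)$ is a normalized sum of independent centred Bernoulli variables, so its fourth moment is bounded uniformly in $N$ and $s$.

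These facts imply convergence of the time integrals. Indeed, take independent uniform times $\tau_1,\dots,\tau_m$ in $[0,t]$. The sum $\frac tm\sum_iY_N^\ell(\tau_i)$ approximates $\int_0^tY_N^\ell$ with mean square error $O(1/m)$. This holds uniformly in $N$, and also for the limit field. For fixed $m$, the sums converge in law. The argument works jointly for finitely many $t$.

Thus $\mathcal A_N^\ell\Rightarrow\mathcal A^\ell$ in finite-dimensional distributions, jointly for finitely many $\ell$. The fourth moment bound gives convergence of second moments as well.

It now follows from (21) that $\mathcal A^\ell(t)$ is Cauchy in $L^2$ as $\ell\downarrow0$. It also follows that $\mathcal A_N$ converges to the limit $\mathcal A$ in finite-dimensional distributions, together with second moments.

By Theorem 1 and (17), $\mathbb E\Gamma_f(t)^2\le Ct^{4/3}$ for all $t>0$. Increments are stationary and $4/3>1$, so Kolmogorov's criterion gives tightness in $C([0,\infty))$. Together with (17), this proves (a).

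Centring, self-similarity and stationarity of increments follow from this convergence. Finally, by (19),
$$\mathbb E\mathcal A(t)^2=4\,(2t)^{4/3}\cdot9\cdot2^{-10/3}f_{\rm KPZ}(0)=9f_{\rm KPZ}(0)\,t^{4/3}.\qquad∎$$

## 7. Proof of Theorem 2(c)

Put $U_j=\mathcal A(j+\frac12)-\mathcal A(j+\frac14)$, and define $U_j^\ell$ from $\mathcal A^\ell$ in the same way. We will show that, for some constant $a$,
$$\mathbb P(U_j>a\text{ for all }0\le j<n)\le Ce^{-cn}.\tag{22}$$
We then show that a Gaussian process with the covariance of $\mathcal A$ violates this bound.

We use the following properties of the landscape from [DOV].

- It is continuous and stationary in time. It is independent on disjoint time intervals and satisfies the metric composition law.
- $\mathcal L(y,0;x,s)+(x-y)^2/s$ is distributed as $s^{1/3}$ times a GUE Tracy–Widom variable.
- For $\ell>0$, the function $y\mapsto\mathcal L(y,0;\ell,s)-\mathcal L(y,0;0,s)$ is nondecreasing. This is the quadrangle inequality.
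- By [DOV, Corollary 10.7], the following i.i.d. variables are almost surely finite:
$$\Xi_j=\sup_{y\in\mathbb R,\ x\in[0,1],\ s\in[1/4,1]}\frac{|\mathcal L(y,j;x,j+s)+(x-y)^2/s|}{1+|y|}.$$

**Step 1: comparison with independent variables.** Let $d_j=\mathfrak h(j+1,0)-\mathfrak h(j,0)$. Call $j$ *$K$-good* if $d_j\le K$ and $\Xi_j\le K$. Metric composition gives
$$\mathfrak h(j+s,x)=\sup_y\{\mathfrak h(j,y)+\mathcal L(y,j;x,j+s)\}.\tag{23}$$
For $K$-good $j$, the case $s=1$, $x=0$ yields
$$\mathfrak h(j,y)-\mathfrak h(j,0)\le K+y^2+K(1+|y|).$$

Now let $x\in[0,1]$ and $s\in[\frac14,\frac12]$. The expression in braces in (23), minus $\mathfrak h(j,0)$, is at most
$$K+2K(1+|y|)+y^2-2(x-y)^2 .$$
At $y=0$ it is at least $-4-K$. Hence all maximizers lie in $[-b(K),b(K)]$, for a deterministic nondecreasing function $b$.

For $\ell\le1$ set
$$R_j^\ell(y)=\frac1\ell\int_{1/4}^{1/2}\big(\mathcal L(y,j;\ell,j+s)-\mathcal L(y,j;0,j+s)\big)\,ds .$$
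This is nondecreasing in $y$. Evaluating (23) at the maximizers for $x=0$ and $x=\ell$ gives
$$R_j^\ell(-b(K))\le U_j^\ell\le R_j^\ell(b(K))\qquad\text{if $j$ is $K$-good}.\tag{24}$$

**Step 2: uniformity in $\ell$.** Fix $y$, and take $K$ large enough that $b=b(K)\ge y$. If $0$ is $K$-good, then
$$R_0^\ell(y)\le U_0^\ell+\big(R_0^\ell(b)-R_0^\ell(-b)\big).$$
The last difference is nonnegative, and the one-point law of $\mathcal L$ shows that its mean is $4b\log2$. The variables $U_0^\ell$ converge in $L^2$. Also, $0$ is $K$-good with probability tending to $1$ as $K\to\infty$. Therefore
$$\lim_{a\to\infty}\limsup_{\ell\downarrow0}\mathbb P(R_0^\ell(y)>a)=0.\tag{25}$$

**Step 3: proof of (22).** Since $d_j\ge\mathcal L(0,j;0,j+1)$,
$$\sum_{j<n}(d_j)_+\le\mathfrak h(n,0)+\sum_{j<n}|\mathcal L(0,j;0,j+1)| .$$
The variable $n^{-1/3}\mathfrak h(n,0)$ has law $F_0$, by (I2) and (I6). So (I3) gives $\mathbb P(\mathfrak h(n,0)>n)\le Ce^{-cn}$. The last sum has i.i.d. terms with exponential moments. Hence, for some $C_0$, we have $\sum_{j<n}(d_j)_+\le C_0n$ outside an event of probability $Ce^{-cn}$.

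Choose $K\ge4C_0$ with $\mathbb P(\Xi_0>K)\le1/8$. Outside the exceptional event, at most $n/4$ indices have $d_j>K$.

By (25), choose $a$ so that $\mathbb P(R_0^\ell(b(K))>a)\le1/8$ for all small $\ell$. The events
$$\{\Xi_j>K\}\cup\{R_j^\ell(b(K))>a\},\qquad 0\le j<n,$$
are independent, and each has probability at most $1/4$. By Hoeffding's inequality, fewer than $n/2$ of them occur, except with probability $e^{-n/8}$.

So with probability at least $1-Ce^{-cn}$, some $K$-good index $j<n$ has $R_j^\ell(b(K))\le a$. By (24), that index has $U_j^\ell\le a$. The constants do not depend on $\ell$, and letting $\ell\downarrow0$ proves (22).

**Step 4: the Gaussian lower bound.** Suppose $\mathcal A$ were Gaussian. By part (b),
$$\operatorname{Cov}(U_i,U_j)\asymp(1+|i-j|)^{-2/3}.$$
The sum $\sum_{j<n}U_j$ has variance of order $n^{4/3}$. Its covariance with each $U_j$, $j<n$, is at least $cn^{1/3}$. Let $\mathcal N$ be this sum normalized to have variance one. Gaussian regression gives
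$$U_j=c_j\mathcal N+U_j',\qquad c_j\ge cn^{-1/3},$$
where the $U_j'$ are centred Gaussians with bounded variances, jointly independent of $\mathcal N$.

A union bound gives $\min_jU_j'\ge-C\sqrt{\log n}$ with probability at least $1/2$. Therefore, for large $n$,
$$\mathbb P(U_j>a\text{ for all }j<n)\ge\tfrac12\,\mathbb P\big(\mathcal N>C'n^{1/3}\sqrt{\log n}\big)\ge\exp\big(-C''n^{2/3}\log n\big).$$
This contradicts (22). ∎
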